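# Proof of a first order Mott insulator to superfluid transition in optical lattices with attractive three-body onsite interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Bose-Hubbard model with an attraction $U_3$ on triply occupied sites, on the square lattice and in every higher dimension. For $|U_3|\gg J\gg\sqrt{U|U_3|}$, where $J$ is the hopping and $U$ the two-body repulsion, we prove that the ground state passes directly from the $n=3$ Mott insulator to a Bose-condensed phase. The transition is of first order in the thermodynamic limit. The density jumps from exactly $3$ to about $\sqrt{2|U_3|/U}$, and the condensate fraction jumps from zero to nearly one. The proof uses no mean field limit and no truncation of the occupation numbers.

---

The Bose-Hubbard (BH) model is the standard setting for the transition between a Mott insulator (MI) and a superfluid (SF) [1], and cold atoms in optical lattices realize it [2]. With two-body repulsion alone the transition is expected to be continuous. Multi-body interactions may change its order.

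Safavi-Naini, von Stecher, Capogrosso-Sansone and Rittenhouse [3] proposed a tunable interaction acting only on triply occupied sites. From Gutzwiller theory and Monte Carlo simulations they predicted first order MI-SF transitions in two dimensions, and a direct transition between the $n=1$ and $n=3$ lobes. Singh, Greschner and Mishra [4] later found a pair superfluid in place of the direct transition, while their cluster mean field theory retained the first order MI-SF lines. The evidence for these lines is therefore numerical, and it is natural to ask whether such a transition occurs in the exact infinite system.

Existing rigorous results do not answer this question. Mott phases, and first order transitions between insulators, can be treated by convergent expansions [5], but these do not control a condensate. Reflection positivity gives condensation of hard-core bosons at half filling [6] and magnetization jumps in classical diluted magnets [7], but it is not available for the present model. For the ordinary BH model, Gutzwiller theory has been derived at infinite coordination number, and its transition has been shown to be continuous [8]. Condensation in the dilute three-dimensional hard-sphere gas was established very recently [9]. We know of no earlier proof that a condensate coexists with a MI in a BH model with nearest neighbor hopping.

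In this Letter we give such a proof for the Hamiltonian of Ref. [3],

$$
H=-J\sum_{\langle xy\rangle}(a_x^\dagger a_y+a_y^\dagger a_x)+\sum_x\Big[\frac U2n_x(n_x-1)-W\delta_{n_x,3}-\mu n_x\Big],\tag{1}
$$

on the torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $J,U>0$ and $W=-U_3>0$. Write $|B|^2=B^\dagger B$ and $\rho=(\mu+2dJ)/U+1/2$. Up to a constant,

$$
H=\sum_{b}h_b+\sum_xV(n_x),\qquad h_{xy}=J|a_x-a_y|^2,\qquad V(n)=\frac U2(n-\rho)^2-W\delta_{n,3},\tag{2}
$$

where $b$ runs over bonds. Let $N$ be the particle number and $N_0=|\Lambda|^{-1}\sum_{x,y}a_x^\dagger a_y$ the condensate number. By SF we mean that $\langle N_0\rangle$ is of order $|\Lambda|$. We vary $\mu$ over the interval $I$ on which $\rho>3$ and $-8dJ\le V(3)\le W$.

**Theorem.** *For each $d\ge2$ there are constants $C_0,C,L_0$ with the following property. Suppose that $L\ge L_0$ and*

$$
\sqrt{C_0UW}\le J\le W/C_0 .\tag{3}
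$$

*Then there is a point*

$$
\mu_L=-2dJ+\tfrac52U+\sqrt{2U(W+\vartheta_LJ)},\qquad -7d\le\vartheta_L\le1,\tag{4}
$$

*such that the following hold for $\mu\in I$.*

*(i) If $\mu<\mu_L$, the ground state is unique and has $N=3|\Lambda|$ exactly. Its condensate number is bounded uniformly in $L$.*

*(ii) If $\mu>\mu_L$, every ground state satisfies*

$$
\big|\langle N\rangle/|\Lambda|-\rho\big|\le\sqrt{2\rho},\qquad \langle N_0\rangle\ge(1-C/\rho)\langle N\rangle .\tag{5}
$$

*(iii) Both kinds of ground state occur at $\mu_L$, and $\mu_L$ converges as $L\to\infty$.*

The range (3) is nonempty whenever $W\ge C_0^3U$.

The underlying picture is simple. The potential $V$ has a narrow well at $n=3$ and a broad well at $n=\rho$, separated by a barrier of order $W$. The transition occurs when the wells are level to within $O(J)$. The difficulty is that any error in the bulk energy of the SF outweighs the surface energy of a sufficiently large droplet.

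We therefore compare every region with the exact, unknown, bulk energy [Eq. (7)]. First, we show that a smallest region violating this comparison contains a single phase. Next, we show that it is phase coherent if it is dense. We then glue copies of it into a state with less than the ground state energy, which is impossible. Finally, we apply the same estimates to the whole torus.

From now on $J=1$ and $R=\sqrt\rho$. The letters $C,\kappa$ denote positive constants that depend only on $d$ and may change from line to line. They do not depend on a further constant $c\ge1$, which is fixed below. The constant $C_0$ is chosen last. On $I$, Eq. (3) gives

$$
W\le U\rho^2\le5W,\qquad c^2\ll W\ll\rho,\qquad U\rho\ll1,\tag{6}
$$

where each small ratio can be made as small as we wish by increasing $C_0$.

Let $e|\Lambda|$ be the lowest eigenvalue of (2) on the full Fock space. A coherent trial state gives $e\le U\rho/2$. For $A\subset\Lambda$, let $\partial A$ be the set of bonds $b$ with exactly one end $x(b)$ in $A$, and put

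$$
H_A^\alpha=\sum_{x\in A}V(n_x)+\sum_{b\subset A}h_b+\sum_{b\in\partial A}|a_{x(b)}-\alpha_b|^2 .
$$

Let $E(A)$ be its lowest eigenvalue, minimized over $\alpha\in\mathbb C^{\partial A}$, with $E(\emptyset)=0$. The minimum exists because $V$ grows quadratically. Our central claim is

$$
E(A)\ge e|A|-c|\partial A|\qquad\text{for all }A\subset\Lambda .\tag{7}
$$

Call $A$ *tight* if it is connected, $|A|>1100$, $E(A)\le e|A|-c|\partial A|$, and all its proper subsets obey (7). A smallest counterexample to (7) is tight if $c\ge1100(8d+1)$, since $E$ is additive over components and $E(A)\ge-8d|A|$. It is not $\Lambda$, for which (7) is an equality. Once (7) is proved, $\Lambda$ itself is tight.

**(a)** We begin with local energy bounds for a tight set $A$. Let $\mathcal H=H_A^\alpha$ at the optimal $\alpha$, with ground state $\Psi$ and energy $E=E(A)$. Taking moduli does not raise the energy, so we take $\alpha_b\ge0$ and $\Psi\ge0$ in the occupation basis. Expectations refer to $\Psi$ unless indicated. Optimality gives $\alpha_b=\langle a_{x(b)}\rangle$.

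We regard each $b\in\partial A$ as a bond to its own *ghost* site, and write $h_b=|a_{x(b)}-\alpha_b|^2$. Put $r_x=\sqrt{n_x+1}$ on real sites and $r=\alpha_b$ on ghosts. Define

$$
g_{xy}=(r_x-r_y)^2,\qquad G_x=\sum_{b\ni x}g_b,\qquad v(n)=\tfrac U2(n-\rho)^2\,\mathbf 1_{n\ne3}.
$$

By (6), $v\ge W/11$ whenever $n\neq 3$ and $r\notin(3R/4,2R)$.

We repeatedly bound a symmetric matrix with nonnegative entries by the diagonal matrix of its row sums. A hop across $xy$ has amplitude at most $r_xr_y$, evaluated either before or after the hop. Hence $h_b\ge g_b-2$.

For $X\subset A$, let $\mathcal H_X$ collect the terms of $\mathcal H$ that involve no real site outside $X$. Let $D_X\ge0$ be the same sum with $v,g_b$ in place of $V,h_b$. Let $\nu$ be the number of bonds joining $X$ to $A\setminus X$. Then

$$
\mathcal H-E\ \ge\ \mathcal H_X-e|X|-(c+1)\nu\ \ge\ D_X-Cc|X| .\tag{8}
$$

To see this, resolve the identity on $X$ in coherent states, as in the Berezin-Lieb inequalities [10]. For $x\in X$ and $y\in A\setminus X$,

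$$
h_{xy}+1=\int\frac{d^2\zeta}{\pi}\,|\zeta\rangle\langle\zeta|_x\otimes|a_y-\zeta|^2 .
$$

Thus $\mathcal H\ge\mathcal H_X+E(A\setminus X)-\nu$. Applying (7) to $A\setminus X$, whose boundary has at most $|\partial A|+\nu$ bonds, gives (8). In particular $\langle h_b\rangle$, $\langle g_b\rangle$ and $\langle v(n_x)\rangle$ are at most $Cc$. It follows that $\langle n_x^2\rangle\le C\rho^2$ and $\langle a_x\rangle\le2R$.

We combine (8) with the identity behind Agmon estimates [11]. Let $\mathcal H'$ differ from $\mathcal H$ by a diagonal term, and let $\mathcal H'\Phi=E'\Phi$ with $\Phi\ge0$. For a bounded function $\chi$ of the occupations,

$$
\langle\chi\Phi,(\mathcal H'-E')\chi\Phi\rangle=\frac12\sum_{n\ne n'}|\mathcal H_{nn'}|\,\Phi(n)\Phi(n')\,[\chi(n)-\chi(n')]^2 .\tag{9}
$$

As a first application take $\Phi=\Psi$. Let $\chi$ be the smaller of $R$ and the distance from $r_x$ to $\{2\}\cup[3R/4,2R]$. A hop changes $r_x$ by at most $1/r_x$, so the right side of (9) is at most $C\langle1+G_x\rangle\le Cc$. Where $\chi\ne0$ we have $v\ge W/11$, so the left side is at least $\langle\chi^2v\rangle/2$ by (8). Using (6), we obtain

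$$
\langle r_x^2\,\mathbf 1_{r_x\le R/2}\rangle\le C,\qquad\langle r_x^4\,\mathbf 1_{r_x\ge3R}\rangle\le\rho .\tag{10}
$$

**(b)** We now show that interfaces are rare. Call a site or ghost *low* if $r\le R/2$ and *high* otherwise. A *wall* is a bond with one end of each type. Put

$$
\lambda_x=(20W+G_x/4)\,\mathbf 1_{x\text{ low}} .
$$

Let $\Phi$ be either $\Psi$ or a normalized nonnegative eigenvector of $\mathcal H-\lambda_x$ with eigenvalue at most $E$. We claim that for every nonempty set $S$ of bonds,

$$
P_\Phi(\text{all bonds of }S\text{ are walls})\le\delta^{|S|},\qquad\delta=e^{-R/2}.\tag{11}
$$

Related uses of (9) appear in Ref. [9], and a Peierls condition for gapless magnets is developed in Ref. [12].

Let $\theta(r)$ equal $-1$ below $R/3$, equal $1$ above $2R/3$, and be linear in between. Put $f_{yz}=1-\max\{\theta(r_y)\theta(r_z),0\}$ and $F=\sum_{b\in S}f_b$. Walls have $f_b=1$. Let $B(b)$ consist of the sites within distance $1100$ of $b$ in $A$. It has at least $1100$ sites.

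If $f_b>0$, then $D_{B(b)}\ge100W$. Otherwise $r$ would change by less than $10\sqrt W$ across $b$ and across each bond of $B(b)$. The interval between the two values of $r$ on $b$ meets $(R/3,2R/3)$, and $W\ll\rho$, so every site of $B(b)$ would have $R/4\le r\le3R/4$. Each would contribute $v\ge W/11$, a contradiction.

Let $X$ consist of $x$, its neighbors in $A$, and all $B(b)$ with $b\in S$. Then $|X|\le C|S|$ and $\lambda_x\le20W+D_X/4$. The sets $B(b)$ have bounded overlap, so

$$
D_X/2\ge25W\,\mathbf 1_{F>0}+\kappa WF .
$$

Take $\chi=e^{RF}$ in (9). A hop changes $F$ by at most $C/\rho$, so $[\chi(n)-\chi(n')]^2\le C\chi(n)\chi(n')/\rho$. It changes $F$ only if it involves an end of a bond of $S$ at which $r\le R$. Its amplitude is then at most $2\rho+g_b$, where $b$ is the bond of the hop. The right side of (9) is therefore at most $\langle\chi^2(C|S|+D_X/4)\rangle_\Phi$, and (8) gives

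$$
\big\langle\chi^2\,(D_X/2-20W-Cc|S|)\big\rangle_\Phi\le0 .
$$

The bracket is at least $\kappa W|S|$ where $F\ge|S|/2$, and at least $-21W|S|$ elsewhere. Hence $e^{2R|S|}P_\Phi(F=|S|)\le Ce^{R|S|}$, which proves (11).

We use Peierls' argument in the following form. Let the vertices of a cube $Q$ in dimension $d$ or $d+1$ be randomly assigned two types. Suppose that any set $S$ of edges consists of walls with probability at most $\epsilon^{|S|}$, where $\epsilon$ is small. Then, for $x,y\in Q$,

$$
P(x\text{ and }y\text{ differ in type})\le C\epsilon,\tag{12}
$$

$$
P(\text{some connected set of }k\text{ vertices has the type opposite to }x)\le C\epsilon+C|Q|e^{-\kappa\sqrt k}.\tag{13}
$$

Indeed, remove the cluster of equal type containing $x$, and take the remaining component that contains $y$ or the given set. This component and its complement are both connected, and the set $S$ of edges between them consists of walls. Such a cut is connected when edges of a common unit square count as adjacent [13]. Hence at most $C^j$ such cuts of size $j$ contain a given edge.

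By the isoperimetric inequality in a cube [14], the smaller side has at most $C|S|^2$ vertices. If it contains a prescribed vertex, then $S$ passes within $C|S|^2$ of that vertex. The total probability of such cuts is at most $\sum_{j\ge1}(Cj^2)^{d+1}(C\epsilon)^j\le C\epsilon$, which proves (12). In (13) the remaining case has $|S|\ge\kappa\sqrt k$, which gives the last term.

Suppose that $A\ne\Lambda$, and let $Q\subset A$ be a largest cube containing a given site. Increasing its side by one takes it out of $A$, so a ghost can be reached from $Q$ in at most $d$ steps. By (11) and (12), the site has the type of this ghost with probability at least $1-C\delta$. The ends of each bond agree with probability at least $1-\delta$, and $A$ is connected. Since the types of ghosts are not random, *all ghosts have the same type*, and each site has that type with probability at least $1-C\delta$.

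We say that we are in the *dense case* if $A\ne\Lambda$ has high ghosts, or if $A=\Lambda$ and $\mathcal H$ is restricted to a sector with $N\ge\rho|\Lambda|/3$. In the latter situation $E$ remains the minimum over all sectors. We claim that in the dense case

$$
P_\Phi(x\text{ low})\le C\sqrt\delta,\qquad\mathcal H-E\ge\lambda_x-1/\rho .\tag{14}
$$

Equation (8), with $X$ consisting of $y$, $x$ and the neighbors of $x$, gives $\langle v(n_y)\rangle_\Phi\le CW$. Hence $\langle n_y^2\rangle_\Phi\le C\rho^2$ for every $y$. The first claim has already been shown for $A\ne\Lambda$. On the torus it follows from (12) and the Cauchy-Schwarz inequality:

$$
\frac\rho3P_\Phi(x\text{ low})\le\frac1{|\Lambda|}\sum_y\langle n_y\mathbf 1_{x\text{ low}}\rangle_\Phi\le\frac\rho4P_\Phi(x\text{ low})+C\rho\sqrt\delta .
$$

For the second claim let $\Phi$ be the lowest eigenvector of $\mathcal H-\lambda_x$. If its eigenvalue is below $E$, the preceding bounds apply. That eigenvalue is then at least $E-\langle\lambda_x\rangle_\Phi\ge E-C\rho\delta^{1/4}\ge E-1/\rho$.

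For a ground state $\Psi$ in the dense case, (14) and $E\le U\rho|A|/2$ also give

$$
\frac1{|A|}\sum_{x\in A}\langle(n_x-\rho)^2\rangle\le2\rho .\tag{15}
$$

**(c)** Next, we establish phase coherence in the dense case. On the torus we assume that $\Psi$ has a definite $N\ge\rho|\Lambda|/2$. Define $s_x^\dagger|n_x\rangle=|n_x+1\rangle$, with $s=1$ on ghosts. We will prove

$$
\mathcal G:=\langle s_{x_0}^\dagger\Psi,\ e^{-T(\mathcal H-E)}s_{x_1}^\dagger\Psi\rangle\ge1-C/\rho .\tag{16}
$$

On the torus this holds for all $x_0,x_1$, with $T$ depending only on $L$ and $d$. For $A\ne\Lambda$ it holds for every site $x_1$, with a suitable ghost $x_0$ and time $T$.

The method is to carry an extra particle along a random route and estimate a second moment. Routes that rarely meet were constructed in Refs. [15] and used to prove order in Refs. [16]. Reference [9] applied such second moments to condensation. Here the routes run in imaginary time, which makes $d=2$ accessible, and their encounters are controlled by operator norms.

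A route takes $T$ steps from $x_0$ to $x_1$, each either staying put or crossing a bond. For two independent routes, let $K$ count the times at which their steps share a site. We need a law for which

$$
\mathbb E\,e^{\epsilon K}\le1+C\epsilon\qquad(0\le\epsilon\le\kappa).\tag{17}
$$

It is enough to construct it between two points of a cube $[0,\ell]^d$ with $\ell\ge1$. At most $d$ fixed steps from a ghost can then be added at the start.

Choose a power of two $T_0\in[4\ell,8\ell)$. Let $Z_0(t)$ move linearly from the first point to the center, arriving at time $T_0/2$, and then linearly to the second point at time $T_0$. Its distance from the exterior of the cube is at least $\min(t,T_0-t)/8$. Put

$$
Z(t)=Z_0(t)+\frac1{104}\sum_{1\le2^j<T_0}2^{3j/4}\,Y_j(t/2^j).
$$

Here $Y_j$ interpolates linearly between its values at the integers. These values vanish at $0$ and $T_0/2^j$, and are otherwise independent and uniform in $[-1,1]^d$.

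In the sup norm the random term has speed at most $1/8$. Thus $Z$ stays in the cube and has speed below $1$. Round $Z$ to the lattice at integer times, and join consecutive points in $d$ steps, one per coordinate. Two routes can meet in the block starting at $t$ only if $|Z(t)-Z'(t)|_\infty\le3$. Call such a time close.

Take $0=t_0<t_1<\dots<t_k\le T_0/2$ and put $u=t_k-t_{k-1}$. If $u\ge2$, choose $j$ with $u/4<2^j\le u/2$. The node of $Y_j$ nearest to $t_k/2^j$ has interpolation weight at least $1/2$ there, and it does not affect $Z$ up to time $t_{k-1}$. Given all other variables, $t_k$ is therefore close with probability at most $Cu^{-3d/4}\le Cu^{-3/2}$. For $u=1$ this bound is trivial.

Iterating and summing over the times, the number $K_1$ of close times in $(0,T_0/2]$ obeys $\mathbb E\binom{K_1}{k}\le C^k$. Hence $\mathbb E(1+\epsilon)^{K_1}\le(1-C\epsilon)^{-1}$. The second half is treated by reversing time, and Cauchy-Schwarz gives (17).

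Now expand $e^{-t(\mathcal H-E)}$ in the hopping. Its kernel is an integral over trajectories $m(\cdot)$ of occupation numbers, with each hop labeled by its oriented bond. The weight $w(m)>0$ is the product of the hop amplitudes and the exponential of minus the integrated diagonal part of $\mathcal H-E$. We set $w=0$ if an occupation is negative. The weight factorizes over sites and ghosts, because a hop contributes at each real end the square root of the larger of the occupations before and after it.

Let $\gamma$ be a step from $x$ to $y$ lasting unit time. We add a particle that makes this hop at a random time with distribution function $q(t)=\sin^2(\pi t/2)$. The resulting weight is

$$
w_\gamma(m)=\sum_t\dot q(t)\,w(m-\gamma_t).
$$

The sum is over the times at which $m$ hops from $x$ to $y$, and $m-\gamma_t$ is $m$ with the added particle deleted. For a step that stays at $x$, we set $w_\gamma(m)=w(m-\mathbf 1_x)$. Here $\mathbf 1_x$ denotes one particle at $x$, and is zero for a ghost.

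For a route $\Gamma$, let $w_\Gamma$ be the product of these weights over its steps. Put $\omega(m)=\Psi(m(0)-\mathbf 1_{x_0})\Psi(m(T)-\mathbf 1_{x_1})$. Then $\int\omega w=\mathcal G$, whereas $\int\omega w_\Gamma=\langle\Psi,e^{-T(\mathcal H-E)}\Psi\rangle=1$ for every route. By Cauchy-Schwarz,

$$
\frac1{\mathcal G}\le\mathbb E_{\Gamma,\Gamma'}\int\omega\,\frac{w_\Gamma w_{\Gamma'}}{w}\le\mathbb E_{\Gamma,\Gamma'}\prod_{i=1}^T\|M_{\gamma_i\gamma_i'}\| .\tag{18}
$$

The kernel $M_{\gamma\gamma'}$ is the integral of $w_\gamma w_{\gamma'}/w$ over trajectories of unit duration with given endpoints.

If $\gamma$ and $\gamma'$ share no site, factorization gives

$$
w(m-\gamma_t)\,w(m-\gamma'_{t'})/w(m)=w(m-\gamma_t-\gamma'_{t'}).
$$

Then $M_{\gamma\gamma'}$ is the kernel of $e^{-(\mathcal H-E)}$ with shifted arguments, and its norm is at most $1$. In general $M_{\gamma\gamma'}\le(M_{\gamma\gamma}M_{\gamma'\gamma'})^{1/2}$ entry by entry, which implies $\|M_{\gamma\gamma'}\|^2\le\|M_{\gamma\gamma}\|\,\|M_{\gamma'\gamma'}\|$. So (16) follows from (17) and (18) once we show

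$$
\|M_{\gamma\gamma}\|\le e^{C/\rho}.\tag{19}
$$

The weight $w_\gamma^2/w$ contains two markers, one for each deleted particle. Let $k$ be $m$ with one particle removed at each marker. While the markers are on different sites, $k$ evolves under $\mathcal H-E\ge0$. While both are on a real site $x$, we have $k_x\ge-1$, and $\mathcal H$ is replaced by the operator $\mathcal H^x$ obtained from the substitutions

$$
V(k_x)\to2V(k_x+1)-V(k_x+2),\qquad\sqrt{k_x}\to\frac{k_x+1}{\sqrt{k_x+2}}.
$$

The second substitution applies to hops between $k_x-1$ and $k_x$. With $\eta_x=1/(k_x+2)$, we claim that

$$
\mathcal H^x-E\ge5\eta_x-C/\rho .\tag{20}
$$

Let $\tilde{\mathcal H}$ be the direct sum of $\mathcal H$, acting on $k_x\ge0$, and the compression of $\mathcal H$ to $n_x=0$, acting on $k_x=-1$. In the second block we evaluate $\lambda_x$ and $G_x$ at $n_x=0$. On the torus the blocks have $N-1$ and $N$ particles, so both are dense. Equations (8) and (14), together with $\mathcal H\ge E$, give

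$$
\tilde{\mathcal H}-E\ge\lambda_x/2+G_x/\rho^2-1/\rho .
$$

The diagonal of $\mathcal H^x-\tilde{\mathcal H}$ is at least $-U-2W\mathbf 1_{x\text{ low}}$. For $k\ge0$ we have $0\le(k+1)/\sqrt{k+2}-\sqrt k\le2(k+2)^{-3/2}$. Hence the absolute row sums of the off-diagonal part are at most $C\eta_x+C\eta_x^{3/2}\sqrt{G_x}$.

When $x$ is low, these errors plus $5\eta_x$ are at most $10W+G_x/8=\lambda_x/2$. When $x$ is high, $\eta_x\le4/\rho$ and they are at most $C/\rho+G_x/\rho^2$. This proves (20). For a ghost, (20) holds with $\mathcal H^x=\mathcal H$ and $\eta_x=\alpha_b^{-2}\le4/\rho$.

Equation (20) proves (19) for a step that stays put. For a step from $x$ to $y$, propagate a vector $f$ and sort the trajectories by the positions of the markers. This gives vectors $f_{xx}(t)$, $f_{xy}(t)=f_{yx}(t)$ and $f_{yy}(t)$, with $f_{xx}(0)=f$ and the others initially zero. We must bound $\|f_{yy}(1)\|$. Besides the evolutions just described, there are two kinds of transition.

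- If one marker hops, $k$ is unchanged. The weight is $\dot q$ times the ratio of the hop amplitudes with and without the other particle deleted. It is therefore at most $\dot q$.
- If both markers use the same hop, one particle of $k$ moves from $y$ to $x$. The weight is $\dot q^2$ divided by the hop amplitude. This equals $\dot q^2\sqrt{\eta_x\eta_y}$, with $\eta_x$ taken before the hop and $\eta_y$ after it.

Put $p=1-q$, so that $\dot q^2=\pi^2pq$. Define $\phi_0=\|f_{xx}\|$, $\phi_1=\|f_{xy}\|/q$, $\phi_2=\|f_{yy}\|/q^2$ and

$$
\mathcal Q=p^2\phi_0^2+2pq\,\phi_1^2+q^2\phi_2^2 .
$$

The time dependence of $p$ and $q$, together with the single hops, contributes to $\dot{\mathcal Q}$ at most

$$
-2\dot q\,\big[p(\phi_0-\phi_1)^2+q(\phi_1-\phi_2)^2\big]\le0 .
$$

The joint hop contributes at most

$$
\pi^2\big[p^2\langle f_{xx},\eta_xf_{xx}\rangle+q^{-2}\langle f_{yy},\eta_yf_{yy}\rangle\big].
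$$

Since $\pi^2<10$, the decay provided by (20) absorbs this term, and $\dot{\mathcal Q}\le C\mathcal Q/\rho$.

As $t\to0$ we have $f_{xy}=O(t^2)$ and $f_{yy}=O(t^3)$, so $\mathcal Q\to\|f\|^2$. Also $\mathcal Q(1)=\|f_{yy}(1)\|^2$. To justify the differentiation, cut off the occupation numbers, which preserves the operator lower bounds, and then remove the cutoff by monotone convergence. This proves (19), and hence (16).

**(d)** We can now prove (7). Let $A$ be a smallest counterexample. We first show that

$$
\frac1{|A|}\sum_{y\in A}\|(a_y-\alpha_b)\Psi\|^2\le C_1\qquad(b\in\partial A),\tag{21}
$$

with $C_1$ independent of $c$. If the ghosts are low, each site is high with probability at most $C\delta$. Then (10) and $\langle n_y^2\rangle\le C\rho^2$ give $\langle n_y\rangle\le C$ for every $y$. Since $\alpha_b^2\le\langle n_{x(b)}\rangle$, (21) follows.

If the ghosts are high, (16) reads $\langle s_y^\dagger\rangle\ge1-C/\rho$. Since $s-1=s(1-s^\dagger)$, this gives $\|(s_y-1)\Psi\|^2\le C/\rho$. The identity $a-R=s(\sqrt n-R)+R(s-1)$ then yields

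$$
\|(a_y-R)\Psi\|^2\le2\langle(n_y-\rho)^2\rangle/\rho+C .\tag{22}
$$

In view of (15), it remains to show that $\psi_x=\langle a_x\rangle$ satisfies $|\psi_x-R|\le C$ at every site.

Let $\xi=(U\rho)^{-1/2}$ be the healing length, so that $1\le\xi\le R/\sqrt W$. For a cube $Q\subset A$ with $\ell\le\xi$ sites per side, the first inequality in (8), together with (14), gives

$$
\sum_{b\subset Q}\langle h_b\rangle+\frac U2\sum_{y\in Q}\langle(n_y-\rho)^2\rangle\le Cc\,\ell^{d-1}.\tag{23}
$$

Let $a_Q$ be the average of $a_y$ over $Q$. The Poincaré inequality for $y\mapsto a_y\Psi$ bounds the average of $\|(a_y-a_Q)\Psi\|^2$ by $Cc\ell$. Apply this to nested cubes containing $x$ whose sides halve, and sum the resulting geometric series of norms. We get $\|(a_x-a_Q)\Psi\|^2\le Cc\ell$ for every $x\in Q$.

Choose $Q\ni x$ as large as possible subject to $\ell\le\xi$. If $\ell=\lfloor\xi\rfloor$, then (22) and (23) give $\|(a_Q-R)\Psi\|^2\le Cc\xi$. Otherwise a ghost lies within $d$ steps of $Q$, and $\langle h_b\rangle\le Cc$ gives $\|(a_Q-\alpha)\Psi\|^2\le Cc\xi$ for its amplitude $\alpha$. In both cases

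$$
\|(a_x-\psi_x)\Psi\|^2\le Cc\xi\le R .\tag{24}
$$

The row sum bound now gives $\langle(r_x-\psi_x)^2\rangle\le R+1$. Since $x$ is high with probability above $1/2$, we have $R/4\le\psi_x\le2R$. By (10), $\operatorname{Var}n_x\le\langle(r_x^2-\psi_x^2)^2\rangle\le CR^3$.

In the equation $\langle[a_x,\mathcal H]\rangle=0$ the ghost terms vanish, because $\alpha_b=\psi_{x(b)}$. What remains is

$$
\sum_{y\in A,\ y\sim x}(\psi_y-\psi_x)=U\langle(n_x-\rho+\tfrac12)a_x\rangle+O(W\sqrt\delta)=U\big[\psi_x(\psi_x^2-\rho)+O(R^2)\big].
$$

The last step uses $0\le\langle n_x\rangle-\psi_x^2\le R$. It also uses that the covariance of $n_x$ and $a_x$ is $O(R^2)$, by (24) and the bound on $\operatorname{Var}n_x$.

The left side is nonpositive at a maximum of $\psi$ and nonnegative at a minimum. Hence $|\psi_x^2-\rho|\le CR$ everywhere, and (21) follows.

We now glue copies of $\Psi$ along Matheron's dead leaves tessellation [17]. Take a sequence of independent uniformly distributed translates of $A$, and assign each site of $\Lambda$ to the first translate that covers it. On the sites assigned to each translate, place the reduced state of the translated $\Psi$. The tensor product of these states is a trial state for $H$.

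The position of a given site within its translate is uniform in $A$. For a given bond, consider the first translate that touches it. The position of the bond is uniform among the parallel bonds with at least one end in $A$, and there are at least $|A|$ of these.

If this position $b$ is inside $A$, the bond has energy $\langle h_b\rangle$. If $b\in\partial A$, the other end belongs to a later translate, at an independent uniform position $y$. Because $\alpha_b=\langle a_{x(b)}\rangle$, the energy is then exactly

$$
\|(a_{x(b)}-\alpha_b)\Psi\|^2+\|(a_y-\alpha_b)\Psi\|^2 .
$$

All bond energies are nonnegative, so averaging and using (21) gives

$$
e|A|\le E(A)+C_1|\partial A| .
$$

With $c=\max\{C_1,1100(8d+1)\}$ this contradicts the choice of $A$. Thus (7) holds, and the estimates (a)–(c) apply to $A=\Lambda$.

**(e)** We turn to the exact quantization of the density. By the Perron-Frobenius theorem, each number sector of the torus has a unique lowest state, which is positive. Let $\Psi$ be such a state with energy $e|\Lambda|$. We show that

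$$
N\ne3|\Lambda|\quad\Longrightarrow\quad P_\Psi(n_x=3)\le1/8\quad\text{for all }x .\tag{25}
$$

Consider trajectories of duration $L/\sqrt W$, with probability weight $\Psi(m_{\rm initial})\,w(m)\,\Psi(m_{\rm final})$. Divide time into $L$ equal slabs, and call one site in one slab a *cell*. A cell is *quiet* if its occupation is $3$ throughout, and *active* otherwise. It is *marked* if its occupation enters or leaves the value $3$, or if it is quiet while some neighboring site differs from $3$ throughout. Whenever a quiet cell and an active cell are adjacent in space or time, one of them is marked.

Fix a set $Y$ of cells, and let $X_j$ be its sites in slab $j$. In this slab we modify the weight in two ways.

- We multiply by $W^{1/4}$ each hop that changes $\mathbf 1_{n_x=3}$ for some $x\in X_j$. Such a hop has amplitude at most $C(1+\sqrt{g_b})$, and $CW^{1/4}(1+\sqrt{g_b})\le g_b/4+C\sqrt W$.
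- We lower the energy by $\kappa W$ for each $x\in X_j$ that has $n_x=3$ and a neighbor with $n_y\ne3$. For such a pair, $v(n_y)+g_{xy}\ge W/11$.

Apply (8) to $X_j$ together with its neighbors. For small $\kappa$, the modified operator $\mathcal H-E$ is at least $-C\sqrt W|X_j|$. The modified propagator of the slab therefore has norm at most $e^{C|X_j|}$.

A hop involves only two cells, and $e^{\kappa\sqrt W}\ge W^{1/8}$. So a trajectory in which all cells of $Y$ are marked gains a factor of at least $W^{|Y|/8}$. Hence

$$
P(\text{all cells of }Y\text{ are marked})\le(CW^{-1/8})^{|Y|}.\tag{26}
$$

Choosing a marked end of each wall, we see that the types quiet and active satisfy the hypothesis of (13), with $\epsilon=2(CW^{-1/8})^{1/(2d+2)}$.

For a connected cluster of active cells, sum $n_x-3$ over its cells at a given time. This sum is constant in time. Indeed, both ends of a hop lie in one cluster, and a site with $n_x\ne3$ at the border of two slabs is active in both. If $N\ne3|\Lambda|$, some cluster has a nonzero sum, and it must meet all $L$ slabs.

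This cluster contains a connected set of $\lfloor L/3\rfloor$ cells. That set remains connected in one of the $2^d$ cubes obtained by cutting the torus at $0$ or $\lfloor L/2\rfloor$ in each direction. By (13), a given cell is then quiet with probability at most $C\epsilon+CL^{d+1}e^{-\kappa\sqrt L}$. If $n_x=3$ initially, the first cell of $x$ is quiet or marked. With (26), this proves (25) for large $C_0$ and $L_0$.

**(f)** Finally, we deduce the theorem. Since $\langle v\rangle\le Cc$, the event that $n_x\ne3$ and $n_x\le3\rho/4$ has probability at most $1/8$. By (25), a ground state with definite $N$ therefore has either $N=3|\Lambda|$ or $N\ge\rho|\Lambda|/2$.

In the second case (15) gives the first bound in (5). Averaging (16) over its endpoints and using $e^{-T(\mathcal H-E)}\le1$ gives $|\Lambda|^{-2}\sum_{x,y}\langle s_xs_y^\dagger\rangle\ge1-C/\rho$. The average of $\|(s_x-s_y)\Psi\|^2$ is thus at most $C/\rho$. With $a=s(\sqrt n-R)+Rs$ and (15), we obtain

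$$
\langle N-N_0\rangle=\frac1{2|\Lambda|}\sum_{x,y}\|(a_x-a_y)\Psi\|^2\le C|\Lambda| .
$$

This is the second bound in (5). Both bounds extend to superpositions of such ground states, because $N_0$ conserves the particle number.

If $V(3)\le-7d$, the product state with three particles per site gives $e\le V(3)+6d<V(3)/8$. A ground state with $N\ne3|\Lambda|$ would have $e\ge V(3)/8$ by (25), so only the Mott state occurs. If $V(3)\ge1$, any state with $N=3|\Lambda|$ has energy at least $|\Lambda|/2>e|\Lambda|$, so only the condensed states occur.

The particle number of ground states is nondecreasing in $\mu$. There is thus a single switching point $\mu_L$, and $-7d\le V(3)\le1$ there, which is (4). Only finitely many sectors compete on $I$, so by continuity both kinds of state are ground states at $\mu_L$.

The ground state energy per site of (1) has a thermodynamic limit, by the usual decoupling of large boxes, and this limit is concave in $\mu$. Its slope is $-3$ to the left of any limit point of $\mu_L$ and at most $-\rho/2$ to the right. The limit point is therefore unique.

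It remains to bound $N_0$ in the Mott state, which does not depend on $\mu$. Fix $\mu$ with $-8d<V(3)<-7d$. The plateau contains this whole interval, so adding or removing a particle costs at least some $\Delta>0$ independent of $L$. The operator $\hat a=|\Lambda|^{-1/2}\sum_xa_x$ commutes with $\sum_bh_b$. Consequently

$$
\Delta\langle N_0\rangle\le\langle[\hat a^\dagger,[H,\hat a]]\rangle=\frac1{|\Lambda|}\sum_x\langle[a_x^\dagger,[V(n_x),a_x]]\rangle\le CW ,
$$

where the last double commutator is diagonal and at most $U(2n_x+1)+CW$. This completes the proof. ∎

In a trap, the local density approximation suggests a sharp step between a coherent core and an $n=3$ shell, the kind of signature discussed in Ref. [3]. Our constants are large and have not been optimized, and the condensed phase has high filling. The theorem does not cover the value $U_3=-1.5U$ simulated in Refs. [3,4], or the $n=1$ lobe. Positive temperature also remains open. In two dimensions it will need a different gluing step, since the phase order used in (21) is then absent.

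In conclusion, we have proved that a strong three-body onsite attraction makes the transition from the $n=3$ MI to the SF first order in every dimension $d\ge2$, throughout the range (3). No phase intervenes, and the density and the condensate fraction jump at the same chemical potential.

---

[1] M. P. A. Fisher, P. B. Weichman, G. Grinstein, and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).

[2] D. Jaksch *et al.*, Phys. Rev. Lett. **81**, 3108 (1998); M. Greiner *et al.*, Nature **415**, 39 (2002).

[3] A. Safavi-Naini, J. von Stecher, B. Capogrosso-Sansone, and S. T. Rittenhouse, Phys. Rev. Lett. **109**, 135302 (2012); arXiv:1202.3054.

[4] M. Singh, S. Greschner, and T. Mishra, Phys. Rev. A **98**, 023615 (2018); arXiv:1710.07316.

[5] C. Borgs, R. Kotecký, and D. Ueltschi, Commun. Math. Phys. **181**, 409 (1996); N. Datta, R. Fernández, and J. Fröhlich, J. Stat. Phys. **84**, 455 (1996); R. Fernández, J. Fröhlich, and D. Ueltschi, Commun. Math. Phys. **266**, 777 (2006).

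[6] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).

[7] L. Chayes, S. Shlosman, and V. Zagrebnov, J. Stat. Phys. **98**, 537 (2000).

[8] S. Farhat, D. Périce, and S. Petrat, arXiv:2603.29562; S. Farhat, M. Lemm, D. Périce, and S. Petrat, arXiv:2612.31448.

[9] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.

[10] F. A. Berezin, Math. USSR Izv. **6**, 1117 (1972); E. H. Lieb, Commun. Math. Phys. **31**, 327 (1973).

[11] S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations* (Princeton University Press, 1982).

[12] C. Yin and A. Lucas, arXiv:2603.13212.

[13] Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013). We use the following statement, with unit squares as the cycles. If a family of cycles generates the cycle space of a graph, then for every splitting of a minimal edge cut into two nonempty parts, some cycle of the family meets both parts.

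[14] B. Bollobás and I. Leader, Combinatorica **11**, 299 (1991). We use that a set of $k$ vertices, filling at most half of a $D$-dimensional cube, is joined to the rest of the cube by at least $\kappa_D k^{1-1/D}$ edges.

[15] I. Benjamini, R. Pemantle, and Y. Peres, Ann. Probab. **26**, 1198 (1998); O. Häggström and E. Mossel, Ann. Probab. **26**, 1212 (1998).

[16] E. Abbe, L. Massoulié, A. Montanari, A. Sly, and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018); C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).

[17] See C. Bordenave, Y. Gousseau, and F. Roueff, Adv. Appl. Probab. **38**, 31 (2006).
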